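\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\e}{\mathbf e}
\newcommand{\h}{\mathbf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ent}{\mathsf H}

\begin{document}

\title{Lindel\"of bounds in $L^p$ for automorphic representations}
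\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider functions on $\Gamma\backslash G$ that lie in one irreducible automorphic representation, and bound their $L^p$-norms, for suitable $p>2$, by Sobolev norms of arbitrarily small order. On hyperbolic manifolds of every dimension this holds for all vectors, and we find the sharp range of $p$. It also holds for all vectors generated by a holomorphic cusp form on any Hermitian domain, and for regular microlocalized vectors on any quasi-split group, such as $\SL_n(\R)$. The lattice need not be arithmetic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local and global estimates}
The Casimir operator on the unit tangent bundle of a compact hyperbolic surface is a wave operator with infinite-dimensional eigenspaces. Local theory controls its eigenfunctions only at the price of derivatives: a quarter of a derivative for the trace on a time-like surface \cite{Ta}, and half a derivative for the $L^6$-norm. Reznikov \cite{R2} found that the loss disappears for traces on tori lying over geodesic circles, and asked what geometric conditions produce such a global gain. His proof rests on a Weyl-type bound for periods \cite{R1}. A companion result of Bernstein and Reznikov \cite[Theorem 2.6]{BR} bounds the $L^4$-norms of the $K$-types in a fixed class one representation.

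Both arguments use the uniqueness of invariant trilinear functionals, which fails for most groups. We show that the global gain does not depend on it, and persists in higher dimension and higher rank.

\subsection{Automorphic representations}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, $K$ a maximal compact subgroup, $\Gamma$ a lattice, and $X=\Gamma\backslash G$. We write $\pi$ for right translation. Let $V$ be the space of smooth vectors of an irreducible closed subspace of $L^2(X)$. We always assume that $V\subset L^\infty(X)$. This is automatic if $X$ is compact or $V$ is cuspidal.

We identify $\g^*$ with $\g$ by the Killing form and fix a basis $Y_1,\dots,Y_m$ of $\g$. For $\xi\in\g^*$ put
\[
|\xi|^2=\sum_j\xi(Y_j)^2,\qquad \Delta_\xi=-\sum_j\bigl(Y_j-i\xi(Y_j)\bigr)^2 .
\]
The Sobolev norms are $\|f\|_{W^s}=\|(1+\Delta_0)^{s/2}f\|_2$. Constants may depend on $V$ and $p$. The general statement we have in mind is the following.

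\begin{conjecture}
For every $G$ there is $p>2$ such that, for every $V$ and $\eps>0$,
\begin{equation}\label{main}
\|f\|_{L^p(X)}\le C_\eps\|f\|_{W^\eps}\qquad(f\in V).
\end{equation}
\end{conjecture}

Our first result settles this for real hyperbolic manifolds, with the optimal $p$. Put
\[
\sigma_n(p)=\max\Bigl(0,\ \frac{n-2}2-\frac np,\ \frac{n-1}2-\frac{3(n-1)}p\Bigr).
\]

\begin{theorem}\label{A}
Let $G=\SO_0(n,1)$, $n\ge2$, and $2\le p<\infty$. For every $\eps>0$,
\[
\|f\|_p\le C_\eps\|f\|_{W^{\sigma_n(p)+\eps}}\qquad(f\in V).
\]
In particular \eqref{main} holds with $p=2n/(n-2)$ for $n\ge3$, and with $p=6$ for $n=2$.

For compact $X$ the exponent $\sigma_n(p)$ cannot be lowered in the following cases:
\begin{enumerate}
\item $n=2,3$, for all $p$ and all tempered class one $V$;
\item $n\ge4$ and $p\le 4n-6$, for infinitely many $V$, whenever $X/K$ contains a closed totally geodesic hypersurface.
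\end{enumerate}
\end{theorem}

The next two results hold in arbitrary rank.

\begin{theorem}\label{B}
Suppose that $G/K$ is Hermitian and $V$ is a lowest weight module, that is, $V$ is generated by a holomorphic (possibly vector-valued) form. Then \eqref{main} holds with $p=2+4/\dim_\R(G/K)$.
\end{theorem}

\begin{theorem}\label{C}
Let $G$ be quasi-split and $\e\in\g$ a regular nilpotent element. There is $p=p(G)>2$ with the following property. For every $V$ there is an integer $l$ such that, for all $\eps>0$ and $T\ge1$,
\begin{equation}\label{micro}
\|f\|_p\le C_\eps T^\eps\,\bigl\|(1+T^{-1}\Delta_{T\e})^lf\bigr\|_2\qquad(f\in V).
\end{equation}
\end{theorem}

A unit vector for which the norm on the right of \eqref{micro} is bounded is \emph{microlocalized} at $T\e$. Such vectors are the building blocks of the method of Nelson and Venkatesh \cite{NV}. In a unitary principal series, a bump of width $T^{-1/2}$ on the flag manifold, multiplied by a suitable wave of frequency $T$, is an example. Theorem \ref{C} thus gives Lindel\"of-strength bounds for the microlocalized vectors of every cuspidal representation of $\SL_n(\R)$.

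\begin{remarks}
1. The bound \eqref{main} controls all restrictions at once. If $O\subset X$ is a compact submanifold of codimension $c$, then the trace inequality \eqref{trace} below, applied to dyadic frequency pieces, gives
\[
\|f\|_{L^2(O)}\le C_\eps\|f\|_{W^{c/p+\eps}},
\]
in place of the Sobolev exponent $c/2$. For $n=2$ every surface, characteristic or not, therefore costs at most $1/6+\eps$ derivatives. Taking for $O$ an orbit of $K$ recovers the Weyl bound $|a_k|\ll|k|^{1/3+\eps}$ of \cite{R1} for spherical Fourier coefficients.

2. In the remark following \cite[Theorem 2.6]{BR}, the authors ask about discrete series, about cusp forms, and about the invariant norm that $L^4(X)$ induces on $V$. Theorem \ref{A} answers these questions up to $\eps$ derivatives. It also shows that the answer extends to hyperbolic manifolds of dimension at most $4$, and in general no further.

3. Sobolev comparisons between invariant norms on a representation are studied in \cite{BGKKS}. Chabert and Lefeuvre \cite{CL} obtained power savings over the local bounds in the related problem of magnetic eigenfunctions on hyperbolic surfaces at the critical energy. In higher rank, \cite{NV} proves qualitative equidistribution of regular microlocalized vectors by Ratner's theorem. We know of no earlier bound of the strength of \eqref{main} or \eqref{micro} in higher rank.

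4. We do not prove the Conjecture in general. For a generic cusp form on $\SL_3$ we reach only the vectors of Theorem \ref{C}. Nor do we control the dependence of the constants on $V$, which is the subject of the conjecture in \cite{R2}.
\end{remarks}

\subsection{Idea of the proof}
The local frequencies of a rapidly oscillating $f\in V$ lie near the nilpotent cone. A nilpotent element can be contracted by conjugation. Hence a small enough piece of $f$ is a translate of a vector of lower frequency, and translation preserves both $V$ and the $L^p$-norm. If $f$ can be split into such pieces at no cost, then the best constant cannot grow like a power of the frequency. We run this argument in a limit where all error terms vanish (Section \ref{limit}).

For Theorems \ref{A} and \ref{B} the splitting is Euclidean decoupling \cite{BD,GOZZ}, iterated in the manner of Pramanik and Seeger \cite{PS}. This route is closed already for $\SL_3$, whose regular orbit contains lines in directions that must be subdivided.

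For Theorem \ref{C} we pass to the scale $T^{-1/2}$. There $G$ looks like a Heisenberg group, and the Casimir operator forces $\exp(t\e)$ to act as a metaplectic shear. An entropy inequality then compares a mixed Gaussian state with a random, more squeezed one. The degree of mixing performs a random walk without drift, so that the total cost is sublinear. The entropy inequality is a relative of the multislicing estimates of B\'enard and He \cite{BH}. The use of Brascamp--Lieb inequalities for such projection estimates also appears in \cite{BH2,Li}.

\section{Representation theory}\label{limit}

\subsection{Frequency windows}
By the closed graph theorem there is an integer $k\ge m$ with $\|f\|_\infty\le C\|f\|_{W^k}$ on $V$. Put $b=6k$ and $l=4k$, and fix $2\le p<\infty$. For $R\ge1$ and $|\xi|=O(R^2)$ define
\[
D_Y=R^{-1}(Y-i\xi(Y)),\qquad H=1-\sum_jD_{Y_j}^2,\qquad
A(\xi,R)=\sup_{0\ne f\in V}\frac{\|f\|_p}{\|H^lf\|_2}.
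\]
We have $[D_Y,D_{Y'}]=R^{-1}D_{[Y,Y']}+iR^{-2}\xi([Y,Y'])$. So the $D_Y$ and the imaginary scalars span a Lie algebra with bounded structure constants. By E.~Nelson's estimates \cite{Ne}, $H$ is essentially self-adjoint, its spectral projections preserve $V$, and
\[
\|D_{Z_1}\cdots D_{Z_j}f\|_2\le C\|H^{a}f\|_2\qquad(j\le2a),
\]
uniformly in $\xi$ and $R$. Consequently
\begin{equation}\label{apriori}
A(\xi,R)\le C(|\xi|+R)^k,\qquad A(\xi,R)\le A(\xi,rR)\le r^{2l}A(\xi,R)\quad(r\ge1).
\end{equation}

We choose frequencies by a standard device, that of P\'olya peaks.

\begin{lemma}\label{peak}
Let $\phi$ be locally bounded on $[0,\infty)$, with $\kappa=\limsup\phi(s)/s$ finite. For each $\eta>0$ there are $s_\nu\to\infty$ such that
\[
\phi(s)-\phi(s_\nu)\le\kappa(s-s_\nu)+\eta|s-s_\nu|+1\qquad(s\ge0).
\]
\end{lemma}

\begin{proof}
We may assume $\kappa=0$. Take $t_\nu\to\infty$ with $\phi(t_\nu)=o(t_\nu)$, and let $s_\nu$ maximize $\phi(s)-\eta|s-t_\nu|$ to within $1$. The triangle inequality gives the stated bound. A bounded subsequence of $s_\nu$ would force $\phi(t_\nu)\le-\eta t_\nu+O(1)$.
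\end{proof}

\subsection{The limit representation}
Call a sequence $(\xi_\nu,R_\nu)$ \emph{admissible} if $R_\nu\to\infty$, $|\xi_\nu|=O(R_\nu^2)$, and
\[
A(\xi_\nu,rR_\nu)\le Cr^bA_\nu\quad(r\ge1),\qquad\text{where }A_\nu=A(\xi_\nu,R_\nu).
\]
Fix such a sequence, and take limits in $\nu$ along a free ultrafilter.

Let $\CS$ consist of the sequences $f=(f_\nu)$ in $V$ that remain bounded in $L^2$ after applying any product of the operators $D_Y$, formed with $(\xi_\nu,R_\nu)$. We factor out the sequences with $\lim\|f_\nu\|_2=0$. These are stable under $D_Y$, since $\|D_Yf_\nu\|^2\le\|D_Y^2f_\nu\|\,\|f_\nu\|$. Let $\CH$ be the completion of $\CS$ for the norm $\lim\|f_\nu\|_2$.

The ultrapower of $L^p(X)$ is isometric to a space $L^p(\Omega)$ \cite{He}. Define $\iota:\CS\to L^p(\Omega)$ by $\iota f=(f_\nu/A_\nu)$, and put $\omega(Y,Y')=\lim R_\nu^{-2}\xi_\nu([Y,Y'])$.

\begin{proposition}\label{lim}
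\begin{enumerate}
\item The operators $U(Y)f=\bigl(e^{-i\xi_\nu(Y)/R_\nu}\pi(\exp(Y/R_\nu))f_\nu\bigr)$ are unitary on $\CH$, are strongly continuous in $Y$, have generators $D_Y$, and satisfy
\[
U(Y)U(Y')=e^{i\omega(Y,Y')/2}U(Y+Y').
\]
The space $\CS$ is dense in the Fr\'echet space $\CH^\infty$ of smooth vectors for $U$.
\item The map $\iota$ extends to a \emph{nonzero} continuous map $\CH^\infty\to L^p(\Omega)$.
\item A bounded sequence $g_\nu\in G$ with $|\Ad(g_\nu)\xi_\nu-\xi_\nu|=O(R_\nu)$ acts unitarily on $\CH$, preserves $\CH^\infty$, and preserves $\|\iota f\|_p$. So does each $U(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The identity
\begin{equation}\label{conj}
\pi(g)^{-1}D_Y\pi(g)=D_{\Ad(g)^{-1}Y}+iR^{-1}(\Ad(g)\xi-\xi)(Y)
\end{equation}
shows that the sequences in (3), among them $\exp(Y/R_\nu)$, act continuously on $\CS$. They preserve $L^2$- and $L^p$-norms.

The group law in (1) follows from the Campbell--Hausdorff formula, because $Zf_\nu=i\xi_\nu(Z)f_\nu+O(R_\nu|Z|)$ in $L^2$. Taylor's formula shows that $\CS$ consists of smooth vectors, with generators $D_Y$. A dense invariant space of smooth vectors is dense in $\CH^\infty$ \cite{Po}. Since $\|\iota f\|_p\le\|H^lf\|$, the map $\iota$ extends, and (3) follows by continuity.

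It remains to see that $\iota\ne0$. Choose $f_\nu$ with $\|H^lf_\nu\|_2=1$ and $\|f_\nu\|_p\ge A_\nu/2$. Let $f'_\nu$ be the spectral projection of $f_\nu$ to $H>r^2$. In that range $1+(H-1)/r^2\le2H/r^2$, so admissibility gives
\[
\|f'_\nu\|_p\le Cr^b(2/r^2)^lA_\nu.
\]
As $b<2l$, this is at most $A_\nu/4$ for a large fixed $r$. The sequence $(f_\nu-f_\nu')$ lies in $\CS$, and its image has norm at least $1/4$.
\end{proof}

\subsection{The commutative case}
Suppose $\omega=0$. Then $U$ has a spectral measure $\mathsf E$ on $\g^*$. For bounded Borel sets $O$ and compact sets $S$ put
\[
a(O)=\sup\{\|\iota f\|_p: f\in\mathsf E(O)\CH,\ \|f\|\le1\},\qquad
\Cp(S)=\inf_{O\supset S\text{ open}}a(O).
\]
Both are subadditive. Let $B_r$ be the closed ball of radius $r$ about $0$. The definition of $A(\xi_\nu,rR_\nu)$ gives
\begin{equation}\label{ball}
\Cp(B_r)\le C\lim A(\xi_\nu,rR_\nu)/A_\nu.
\end{equation}

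\begin{lemma}\label{null}
The support of $\mathsf E$ is not covered by countably many compact sets of capacity zero.
\end{lemma}

\begin{proof}
Otherwise enlarge the $j$-th set to an open set $O_j$ with $a(O_j)\le2^{-j}\eps$. Finitely many $O_j$ cover the part of the support in $B_r$, so $a(B_r)\le\eps$. Thus $\iota$ kills all vectors with compact spectrum. These are dense in $\CH^\infty$, contradicting Proposition \ref{lim}(2).
\end{proof}

\section{Decoupling}

\subsection{Orbits of height two}
Let $W(V)$ be the set of $\zeta\in\g^*$ for which there are $T_\nu\to\infty$ and unit vectors $f_\nu\in V$ with
\[
T_\nu^{-j}Z_1\cdots Z_jf_\nu-i^j\zeta(Z_1)\cdots\zeta(Z_j)f_\nu\to0
\]
for all $j$ and all $Z_1,\dots,Z_j\in\g$. This is the form of the wave front set that we use. It is a $G$-invariant cone. The center of the enveloping algebra acts on $V$ by scalars, so homogeneous invariant polynomials of positive degree vanish on $W(V)$. Hence $W(V)$ is a finite union of nilpotent orbits.

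A nilpotent $\e\neq0$ lies in an $\mathfrak{sl}_2$-triple whose semisimple element $\h$ gives a grading $\g=\bigoplus\g_j$, with $\e\in\g_2$. We say that $\e$ has \emph{height two} if $\g_j=0$ for $|j|>2$. In that case define quadratic maps
\[
Q_j(x)=\tfrac12[x,[x,\e]],\qquad x\in\g_{-j},\quad j=1,2.
\]
For any quadratic map $Q$ put
\[
\gamma(Q)=\max_F\Bigl\{\Bigl(\frac12-\frac1p\Bigr)\dim F-\frac2p\dim\operatorname{span}Q(F)\Bigr\},
\]
where $F$ runs over the linear subspaces of the source, including $0$.

\begin{theorem}\label{D}
Suppose that all nonzero $\e\in W(V)$ have height two, and let $\sigma\ge0$ be an upper bound for $\gamma(Q_1)+\gamma(Q_2)$ over all of them. Then $\|f\|_p\le C_\eps\|f\|_{W^{\sigma+\eps}}$ on $V$ for every $\eps>0$.
\end{theorem}

\subsection{Decoupling for the capacity}
We use the theorem of Guo, Oh, Zhang and Zorin-Kranich \cite[Theorem 1.1]{GOZZ} in the following form. Let $\theta$ run over the cubes of a grid of mesh $\delta$ in a bounded subset of the source of $Q$, and put
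\[
\theta^*=\{(x,y):\operatorname{dist}(x,\theta)\le C_0\delta,\ |y-Q(x)|\le C_0\delta^2\}.
\]
If $F_\theta$ has Fourier support in $\theta^*$, then
\begin{equation}\label{dec}
\Bigl\|\sum F_\theta\Bigr\|_p\le C_\eps\delta^{-\gamma(Q)-\eps}\Bigl(\sum\|F_\theta\|_p^2\Bigr)^{1/2}.
\end{equation}
Indeed, their exponent is a maximum of terms $(d'-\mathfrak d)(\frac12-\frac1p)-\frac{2j}p$. Here, on some subspace of dimension $d'$ and after linear changes, all but $j$ components of $Q$ depend on only $\mathfrak d$ variables. These components vanish on a subspace of dimension $d'-\mathfrak d$, so each term is at most $\gamma(Q)$. The choice of $C_0$ affects only the constant.

\begin{lemma}\label{capdec}
Assume $\omega=0$. Let $\Lambda$ be a linear map on $\g^*$, and let $S_\theta$ be compact sets with $\Lambda S_\theta\subset\theta^*$. Then
\[
\Cp\Bigl(\bigcup S_\theta\Bigr)\le C_\eps\delta^{-\gamma(Q)-\eps}\max_\theta\Cp(S_\theta),
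\]
with $C_\eps$ independent of $\Lambda$.
\end{lemma}

\begin{proof}
Take small open neighborhoods $O_\theta$ of $S_\theta$. A vector $f\in\mathsf E(\bigcup O_\theta)\CH$ is an orthogonal sum of vectors $f_\theta\in\mathsf E(O_\theta)\CH$. Let $\varphi\neq0$ be a Schwartz function with very small Fourier support, and put
\[
F_\theta(y)=\varphi(y)\,\iota\,U(\Lambda^*y)f_\theta.
\]
This $L^p(\Omega)$-valued function has Fourier support in $\theta^*$, after doubling $C_0$. Its $L^p$-norm is $\|\varphi\|_p\|\iota f_\theta\|_p$, and likewise for the sum over $\theta$. Apply \eqref{dec} at almost every point of $\Omega$, integrate, and use Minkowski's inequality. Since $\|\iota f_\theta\|_p\le a(O_\theta)\|f_\theta\|$, the lemma follows on shrinking the $O_\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
Let $\kappa=\limsup\log A(0,R)/\log R$, so that $\kappa\le k$. By dyadic spectral decomposition for $\Delta_0$, it suffices to prove $\kappa\le\sigma$. Suppose that $\kappa>\kappa'>\sigma$. Lemma \ref{peak} and \eqref{ball} give an admissible sequence $(0,R_\nu)$ for which
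\begin{equation}\label{small}
\Cp(B_r)\le Cr^{\kappa'}\qquad(r\le1).
\end{equation}
By Proposition \ref{lim}(3) and \eqref{conj}, the capacity is invariant under $\Ad(G)$.

The support of $\mathsf E$ lies in $W(V)$. To see this, take unit vectors with spectrum in shrinking neighborhoods of a point of the support, approximate them in $\CH^\infty$ by elements of $\CS$, and choose indices $\nu$ diagonally.

By \eqref{small}, $\Cp(\{0\})=0$. In view of Lemma \ref{null} and invariance, we need only find, for each nonzero $\e\in W(V)$, a compact set of capacity zero containing a neighborhood of $\e$ in its orbit.

Let $N$ be large. Define $S(\alpha,\beta)$ to be the set of points
\[
\zeta=\Ad(\exp(w+z))v,\qquad w\in\g_{-1},\ z\in\g_{-2},\ v\in\g_2,
\]
with $|w|\le\alpha$, $|z|\le\beta$ and $|v-\e|\le N^{-2}$. The subgroup with Lie algebra $\g_{\ge0}$ moves $\e$ within $\g_2$. So $S=S(1,1)$ contains a neighborhood of $\e$ in its orbit. We claim that, for all $t>0$,
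\begin{equation}\label{step}
\Cp(tS)\le C_\eps N^{\sigma+2\eps}\Cp(C_1N^{-1}tS),
\end{equation}
with $C_\eps$ and $C_1$ independent of $N$ and $t$.

For bounded $w$ and $z$, the graded components of $\zeta$ satisfy, up to errors $O(N^{-2})$,
\[
\zeta_1=[w,\e],\qquad\zeta_0=[z,\e]+Q_1(w),\qquad\zeta_{-2}=Q_2(z)+O(|w|^2).
\]
The map $\ad\e$ is injective in negative degrees, and $\g_0=[\g_{-2},\e]\oplus(\g_0\cap\ker\ad\e)$. Moreover $Q_1(w)\in\ker\ad\e$, by the Jacobi identity and $\g_3=0$. Hence there are fixed linear maps with
\[
\Lambda_1\zeta=(w,Q_1(w))+O(N^{-2}),\qquad
\Lambda_2\zeta=(z,Q_2(z))+O(|w|^2+N^{-2}).
\]

First divide $w$ into cubes of side $1/N$, and apply Lemma \ref{capdec} with $\Lambda_1/t$. The piece centered at $w_0$ is moved into $tS(C/N,C)$ by $\Ad(\exp(-w_0))$. (If $\g_{-1}=0$, this step is omitted.) On that set $|w|^2=O(N^{-2})$, so we may divide $z$ into cubes of side $1/N$ and apply the lemma with $\Lambda_2/t$. Each new piece is conjugate into
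\[
tS(C_1/N,C_1/N)\subset tS(r,r^2),\qquad r^2=C_1/N.
\]
Finally, $S(r,r^2)=\Ad(\exp(-\h\log r))(r^2S)$. This proves \eqref{step}.

Iterate \eqref{step} $j$ times and use \eqref{small}:
\[
\Cp(S)\le C\bigl(C_\eps N^{\sigma+2\eps}(C_1/N)^{\kappa'}\bigr)^j.
\]
Choose $2\eps<\kappa'-\sigma$, and then $N$ so large that the bracket is less than $1$. We obtain $\Cp(S)=0$, as required.\qed

\section{Hyperbolic manifolds and holomorphic forms}

\subsection{The upper bound in Theorem \ref{A}}
Realize $\mathfrak{so}(n,1)$ by conformal vector fields on $\R^{n-1}$. The constant, linear and quadratic fields form $\g_{-2}$, $\g_0$ and $\g_2$. Up to sign, every nonzero nilpotent is conjugate to the field
\[
Q(x)=(x_1^2-|x'|^2,\ 2x_1x'),\qquad x=(x_1,x').
\]
It has height two, with $\g_{\pm1}=0$ and $Q_2=\pm Q$.

If $0\ne F\subset\{x_1=0\}$, then $Q(F)$ spans a line, and $F$ contributes at most $\frac{n-2}2-\frac np$ to $\gamma(Q)$. Otherwise a nonzero $F$ contains some $u$ with $u_1\ne0$. The polarization
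\[
x\mapsto(u_1x_1-u'\cdot x',\ u_1x'+x_1u')
\]
is then injective and maps $F$ into the span of $Q(F)$. Such an $F$ contributes at most $(\frac12-\frac3p)\dim F$. Therefore $\gamma(Q)\le\sigma_n(p)$, and Theorem \ref{D} applies.

\subsection{Sharpness in Theorem \ref{A}}
For a compact submanifold $O\subset X$ of codimension $c$, the Sobolev inequality on balls of radius $1/T$ gives
\begin{equation}\label{trace}
\|f\|_{L^p(O)}\le C\sum_{a\le m+1}T^{c/p-a}\|\nabla^af\|_{L^p(X)}\qquad(T\ge1).
\end{equation}

Let $X$ be compact and $V$ tempered, with a nonzero $K$-fixed vector $\phi$. Let $G'=\SO_0(j,1)\subset G$, where $j\ge2$. Let $G'_T$ consist of the elements of $G'$ that move the base point by at most $\log T$; its volume is $\asymp T^{j-1}$. For a bounded function $\chi$ put
\[
f=\int_{G'_T}\chi(g)\pi(g)\phi\,dg.
\]
The restriction of $V$ to $G'$ is tempered. By Herz's majorization principle (see \cite{CHH}), averaging over $G'_T$ with a bounded weight has operator norm
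\[
\ll\int_{G'_T}\Xi_{G'}\ll T^{(j-1)/2}\log T,
\]
where $\Xi_{G'}$ is the Harish-Chandra function. Since $\|\Ad(g)^{-1}\|\ll T$ on $G'_T$, differentiation and interpolation give $\|f\|_{W^s}\ll T^{s+(j-1)/2}\log T$ for $s\ge0$. Suppose that $\|\cdot\|_p\ll\|\cdot\|_{W^\sigma}$ on $V$, with $\sigma\ge0$. Then \eqref{trace} gives
\begin{equation}\label{test}
\|f\|_{L^p(O)}\ll T^{c/p+\sigma+(j-1)/2}\log T.
\end{equation}

First take $j=n$, $O=\{x_0\}$ and $\chi(g)=\overline{\phi(x_0g)}$. Then $f(x_0)\gg T^{n-1}$, because $G'_T$ contains $\gg T^{n-1}$ fundamental domains. So $\sigma\ge\frac{n-1}2-\frac{\dim G}p$. For $n=2,3$ we have $\dim G=3(n-1)$, which proves case (1).

Next let $j=n-1$, and let $O$ be a compact $G'$-orbit, so that $c=n$. The image in $X/K$ of the invariant measure on $O$ is not a smooth function. Hence $\int_O\phi\ne0$ for Laplace eigenfunctions $\phi$ with arbitrarily large eigenvalue, and these generate tempered representations. With $\chi=1$ we have $|\int_Of|\asymp T^{n-2}$. Now \eqref{test} gives $\sigma\ge\frac{n-2}2-\frac np$. For $p\le4n-6$ the positive part of this bound is $\sigma_n(p)$, which proves case (2).\qed

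\subsection{Proof of Theorem \ref{B}}
Let $Z\in\mathfrak k$ define the complex structure, with the sign chosen so that $-iZ$ is bounded below on $V$. Then $W(V)$ lies in the closed convex cone
\[
\mathcal C=\{\zeta:\zeta(\Ad(g)Z)\ge0\text{ for all }g\in G\}.
\]
The conjugates of $Z$ span $\g$, so $\mathcal C$ contains no affine line.

Let $0\ne\e\in W(V)$ and $0\ne x\in\g_{-j}$, with $j>0$. If $[x,[x,\e]]=0$, then the orbit of $\e$ contains the line $\e+\R[x,\e]$, which is impossible. Take $j$ to be the top degree of the grading. Then $\g_{2-2j}\ne0$, so $j\le2$ and $\e$ has height two.

We have also shown that $Q_1$ and $Q_2$ vanish only at $0$. Thus $\dim\operatorname{span}Q_j(F)\ge1$ for $F\ne0$, whereas $\dim F\le\dim G/K$. It follows that $\gamma(Q_j)=0$ for $p=2+4/\dim(G/K)$. Apply Theorem \ref{D}.\qed

\section{Microlocalized vectors}

We now prove Theorem \ref{C}.

\subsection{Regular nilpotents}
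Let $\z$ be the centralizer of $\e$. We use two facts of Kostant \cite{Ko}. The gradients at $\e$ of the homogeneous invariant polynomials span $\z$. Also, under an $\mathfrak{sl}_2$-triple containing $\e$, the algebra $\g$ is a sum of irreducible modules of odd dimensions $n_i+1\ge3$.

The form $\langle\e,[Y,Y']\rangle$ is symplectic on $E=\g/\z$. Put $a_r=\exp(\frac12\h\log r)$, so that $\Ad(a_r)\e=r\e$. The maps
\[
u_t=\Ad(\exp t\e),\qquad s_r=r^{1/2}\Ad(a_r)
\]
induce symplectic maps of $E$. We can identify $E=\bigoplus E_i$, where $E_i$ is the space of polynomials in $y$ of degree less than $n_i$, in such a way that
\begin{equation}\label{coords}
(u_tx)(y)=x(y+t),\qquad s_ry^a=r^{(n_i-1)/2-a}y^a.
\end{equation}
In particular $s_ru_ts_r^{-1}=u_{rt}$. Let $q>1$ be given by Proposition \ref{shear} for these $n_i$, and put $p=2q$.

\subsection{Reduction to the scale $T^{1/2}$}
Set
\[
\tilde A(T)=\sup_{\rho\ge1}\rho^{-b}A(T\e,\rho T^{1/2}),\qquad
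\kappa=\limsup\frac{\log\tilde A(T)}{\log T}\le k.
\]
We must show that $\kappa\le0$. Suppose that $\kappa>0$. Lemma \ref{peak} gives $T_\nu\to\infty$ with
\begin{equation}\label{desc}
\tilde A(T_\nu/r)\le Cr^{-\kappa/2}\tilde A(T_\nu)\qquad(1\le r\le T_\nu).
\end{equation}
Choose $\rho_\nu$ attaining $\tilde A(T_\nu)$ to within a factor $2$, and put $\xi_\nu=T_\nu\e$ and $R_\nu=\rho_\nu T_\nu^{1/2}$. Then
\begin{equation}\label{widths}
A(\xi_\nu,rR_\nu)\le2r^bA_\nu\qquad(r\rho_\nu\ge1),
\end{equation}
so the sequence is admissible. By \eqref{desc}, $\tilde A(T_\nu)\gg1$. Hence \eqref{apriori} gives $\rho_\nu\ll T_\nu^{1/5}$, and in particular $R_\nu/T_\nu\to0$.

Let $P$ be a homogeneous invariant polynomial of degree $j\ge2$. Its symmetrization acts on $V$ by a scalar. Substitute $Y=i\xi_\nu(Y)+R_\nu D_Y$ and use $P(\e)=0$. For $f\in\CS$ this gives
\[
T_\nu^{j-1}R_\nu\|D_{\nabla P(\e)}f_\nu\|_2\ll T_\nu^{j-2}R_\nu^2.
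\]
Therefore $D_Z=0$ on $\CH$ for all $Z\in\z$.

Suppose that $\rho_\nu\to\infty$ along the ultrafilter. Then $\omega=0$, and $\mathsf E$ is supported in $\z^\perp=[\g,\e]$. By \eqref{conj}, the sequence $\exp(R_\nu T_\nu^{-1}Y)$ translates spectra by $[Y,\e]$, and it preserves the capacity. By \eqref{ball} and \eqref{widths}, $\Cp(B_r)\ll r^b$. A compact subset of $[\g,\e]$ is covered by $O(r^{-m})$ such translates of $B_r$. As $b>m$, it has capacity zero, contradicting Lemma \ref{null}.

So we may assume that $\rho_\nu$ is bounded. By \eqref{apriori} we can replace it by $1$. We obtain an admissible sequence with $R_\nu=T_\nu^{1/2}$ and $A_\nu\asymp\tilde A(T_\nu)$.

\subsection{The Weil representation}
Now $U$ is a representation of the Heisenberg group of $E$. By the Stone--von Neumann theorem, $\CH=L^2(\R^d)\otimes\mathcal M$, where $2d=\dim E$. For the facts below on metaplectic operators and Wigner functions, see \cite{Fo}.

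Let $Y^j$ be the basis dual to $Y_j$ under the Killing form. Since $\langle\e,\e\rangle=0$, the Casimir operator equals
\[
\sum_jY_jY^j=T_\nu\sum_jD_{Y_j}D_{Y^j}+2iT_\nu\,\e.
\]
It is a scalar on $V$. Hence $\e$ acts on $\CS$ as $\frac i2\sum D_{Y_j}D_{Y^j}$, a quadratic operator on the first tensor factor. The constant sequence $\exp(t\e)$ preserves $\CS$, which is therefore a core for its generator. It follows that $\exp(t\e)$ acts as $M_t\otimes1$, where $M_t$ is a metaplectic operator for $u_t$.

Fix a unit vector $\mu\in\mathcal M$, and write $\iota\psi=\iota(\psi\otimes\mu)$ for Schwartz functions $\psi$. The operators $U(z)$, $z\in E$, and $M_t$ preserve $\|\iota\psi\|_p$. They also preserve the norms of square functions, since
\begin{equation}\label{square}
\Bigl\|\Bigl(\sum|\iota\psi_j|^2\Bigr)^{1/2}\Bigr\|_p^p=c_p\,\mathbb E\Bigl\|\iota\sum\gamma_j\psi_j\Bigr\|_p^p
\end{equation}
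for independent standard complex Gaussians $\gamma_j$.

Fix a centered Gaussian unit vector $\psi_1$, and let $\psi_r$ be its image under a metaplectic operator for $s_r$. We claim that
\begin{equation}\label{squeeze}
\|\iota\psi_r\|_p\le Cr^{-\kappa/2}\qquad(r\ge1).
\end{equation}
Indeed, conjugation by $\pi(a_r)$ turns the operator $D_Y$ of the window $(T\e/r,(T/r)^{1/2})$ into the operator $D_{s_rY}$ of the window $(T\e,T^{1/2})$. Applying \eqref{desc} to $\pi(a_r)^{-1}f_\nu$, we get
\[
\|\iota f\|_p\le Cr^{-\kappa/2}\Bigl\|\Bigl(1-\sum_jD_{s_rY_j}^2\Bigr)^lf\Bigr\|
\]
on $\CS$, and hence on $\CH^\infty$. For $f=\psi_r\otimes\mu$ the last norm is independent of $r$.

\subsection{Mixed states}
We regard Wigner functions as densities on $E$, so that $U(z)$ translates them by $z$. Let $\mathcal N_\Sigma$ be the centered normal law with covariance $\Sigma$. A centered Gaussian unit vector $\psi$ has Wigner function $\mathcal N_{\Cov\psi}$. If $\Sigma\ge\Cov\psi$, define
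\[
\varrho_\Sigma=\int|\iota U(z)\psi|^2\,d\mathcal N_{\Sigma-\Cov\psi}(z)\in L^q(\Omega),\qquad
\Phi(\Sigma)=\log\|\varrho_\Sigma\|_q^q\in[-\infty,\infty).
\]
This does not depend on the choice of $\psi$. Indeed, $\psi\otimes\bar\psi'\mapsto\iota\psi\,\overline{\iota\psi'}$ extends continuously to operators with Schwartz kernel, and $\varrho_\Sigma$ is the image of the operator whose Wigner function is $\mathcal N_\Sigma$. By \eqref{square},
\begin{equation}\label{inv}
\Phi(u_t\Sigma u_t^{\top})=\Phi(\Sigma)\qquad(t\in\R).
\end{equation}

Let $L$ be a large integer. For $\tau\ge0$ and a vector $g=(g_i)$ with all $g_i\ge\frac12$, let $\Sigma(\tau,g)$ be the covariance under which the coordinates $x_i^{(a)}(0)$ are independent, with standard deviations
\[
L^{\,g_i+\tau((n_i-1)/2-a)}.
\]
By \eqref{coords}, $\Sigma(\tau,g)\ge2\Cov\psi_{L^\tau}$ once $L$ is large. Write $\Phi(\tau,g)=\Phi(\Sigma(\tau,g))$. Minkowski's inequality and \eqref{squeeze} give
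\begin{equation}\label{end}
\Phi(\tau,g)\le C-\kappa\tau\log L,
\end{equation}
with $C$ independent of $L$, $\tau$ and $g$.

For $0\le s<1$ put $v_i(s)=\lfloor sn_i\rfloor-(n_i-1)/2$. Then $\int_0^1v_i(s)\,ds=0$.

\begin{lemma}\label{walk}
If $g_i\ge n_i/2$ for all $i$, then
\[
\Phi(\tau,g)\le C+\int_0^1\Phi(\tau+1,g+v(s))\,ds,
\]
with $C$ independent of $L$, $\tau$ and $g$.
\end{lemma}

\begin{proof}
Put $r=L^{\tau+1}$. Change coordinates on $E$ by $s_r^{-1}$, and then divide $E_i$ by $L^{g_i-(n_i-1)/2}$. In these coordinates, and in the notation of the Appendix:
\begin{itemize}
\item $u_{rt}$ becomes $u_t$;
\item the standard deviations of $\Sigma(\tau,g)$ are the sides of the box $B$;
\item those of $\Sigma(\tau+1,g+v(s))$ are the sides of $I_s$;
\item $\Cov\psi_r=O(1/L)$.
\end{itemize}

Let $\varrho(z)=|\iota U(z)\psi_r|^2$. By \eqref{square}, the $L^q(\Omega)$-norm of the average of $\varrho$ over a box does not change when the box is translated. A normal density is bounded below by a multiple of the normalized indicator of a box of the same shape, and above by a summable combination of its translates. So for each of the boxes $u_tB$ ($0\le t\le1$) and $I_s$, this norm is uniformly comparable to $\|\varrho_\Sigma\|_q$ for the corresponding covariance $\Sigma$. By \eqref{inv}, all the boxes $u_tB$ correspond to the same value $\Phi(\tau,g)$.

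At almost every point of $\Omega$, apply Proposition \ref{shear} to $\varrho$ restricted to a large cube in $E$. Exponentiate, integrate over $\Omega$, and use H\"older's inequality on the right. Dividing by the volume of the cube and letting the cube exhaust $E$, we obtain the lemma.
\end{proof}

\subsection{End of the proof of Theorem \ref{C}}
Let $J$ be a large integer. Start a random walk at $g^{(0)}=(J^{2/3},\dots,J^{2/3})$, with independent steps $v(s)$, where $s$ is uniform in $[0,1)$. Let $\tau_*$ be the minimum of $J$ and the first time at which some $g_i<n_i/2$. At time $\tau_*$ we still have $g_i\ge\frac12$.

The steps are bounded and have mean zero. By Kolmogorov's inequality, $\mathbb P(\tau_*<J)=O(J^{-1/3})$, so $\mathbb E\tau_*\ge J/2$ for large $J$. Iterating Lemma \ref{walk} up to time $\tau_*$ and using \eqref{end}, we find
\[
\Phi(0,g^{(0)})\le C(J+1)-\tfrac12\kappa J\log L.
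\]
Fix $L$ so large that the right side is at most $C-J$.

A pointwise comparison of normal densities gives, with $\mathbf1=(1,\dots,1)$,
\[
\Phi(0,\mathbf 1)\le\Phi(0,g^{(0)})+O(J^{2/3}\log L).
\]
Letting $J\to\infty$, we conclude that $\Phi(0,\mathbf1)=-\infty$. Thus $\iota U(z)\psi_1=0$ for all $z\in E$. The vectors $U(z)\psi_1$ span a dense subspace of the Schwartz space, and $\mu$ was arbitrary. Hence $\iota=0$, contradicting Proposition \ref{lim}(2).\qed

\appendix
\section{An inequality for sheared boxes}

Let $E=\bigoplus E_i$, where $E_i$ is the space of real polynomials of degree less than $n_i$, and let $(u_tx)(y)=x(y+t)$. We use the coordinates $x_i^{(a)}(0)$, $0\le a<n_i$.

Fix an integer $L\ge2$. Let $B$ be the coordinate box with side $L^a$ in the coordinate $x_i^{(a)}(0)$. For $0\le s<1$, let $I_s$ be the box with side $L^{\lfloor sn_i\rfloor}$ in every coordinate of $E_i$. Each box $P$ defines a lattice tiling with a vertex at $0$. We write $\varrho_P$ for the function obtained by averaging $\varrho$ over the tiles.

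\begin{proposition}\label{shear}
There are $q>1$ and $C$, depending only on the $n_i$, such that for all $L$ and all compactly supported integrable $\varrho\ge0$,
\[
\log\int_0^1\|\varrho_{u_tB}\|_q^q\,dt\le C+\int_0^1\log\|\varrho_{I_s}\|_q^q\,ds.
\]
\end{proposition}

We write $\Ent$ for Shannon entropy and $\mathrm{KL}$ for relative entropy. Let $(x,t)$ be a bounded random element of $E\times[0,1]$, and suppose that
\[
\mathcal D=\mathbb E\,\mathrm{KL}\bigl(\text{law of $t$ given $x$}\,\|\,dt\bigr)<\infty.
\]
The mutual information of $x$ and $t$ is at most $\mathcal D$. We write $[\,\cdot\,]_\delta$ for rounding to the grid of mesh $\delta$, and $J^j_tx_i=(x_i^{(a)}(-t))_{a<j}$ for the jet of $x_i$ at $-t$.

\begin{lemma}\label{jet}
Let $1\le j<n=n_i$, let $\delta>0$, and let $w$ be a discrete function of $x$. Then
\[
\Ent\bigl([J_t^jx_i]_\delta\mid w,t\bigr)\ge\frac jn\,\Ent\bigl([x_i]_\delta\mid w\bigr)-C(\mathcal D+1).
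\]
\end{lemma}

\begin{proof}
By dilation we may take $\delta=1$. Put $N=n^4$, and let $\mathbf t=(t_1,\dots,t_N)$ have distinct entries.

Let $F\subset E_i$ have dimension $d$, with $0<d<n$. Its Wronskian is a nonzero polynomial of degree less than $n^2$. Whenever the Wronskian does not vanish at $-t$, we have
\[
\dim J^j_tF=\min(j,d)\ge(jd+1)/n.
\]
Hence $\sum_a\dim J^j_{t_a}F\ge(N-n^2)(jd+1)/n\ge Njd/n$.

This is the finiteness criterion of \cite{BCCT} for the Brascamp--Lieb constant $\beta(\mathbf t)$ of the maps $J^j_{t_a}$, with exponents $n/(jN)$. In its entropy form \cite{CC}, the Brascamp--Lieb inequality reads
\[
h(Z)\le\frac n{jN}\sum_ah(J^j_{t_a}Z)+\log\beta(\mathbf t),
\]
where $h$ is differential entropy. Apply it to a uniformly random point $Z$ of the unit cube containing $x_i$. This gives the same inequality for the Shannon entropies of the rounded variables, with an error $O(1)$.

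The constant $\beta$ is a supremum over Gaussians \cite{BCCT}, so it is semialgebraic in $\mathbf t$. It therefore satisfies a nontrivial polynomial equation, and is bounded almost everywhere on $[0,1]^N$ by the reciprocal of the absolute value of a nonzero polynomial. Thus $\int\beta^c\,d\mathbf t<\infty$ for some $c>0$.

Now draw $t_1,\dots,t_N$ independently from the law of $t$ given $x$. The relative entropy of $\mathbf t$ with respect to Lebesgue measure is at most $N\mathcal D$, as is its mutual information with $x$. The variational formula for relative entropy gives $\mathbb E\log\beta(\mathbf t)\le C(\mathcal D+1)$. Apply the rounded inequality conditionally on $(w,\mathbf t)$, and use
\begin{align*}
\Ent([x_i]_1\mid w,\mathbf t)&\ge\Ent([x_i]_1\mid w)-N\mathcal D,\\
\Ent([J^j_{t_a}x_i]_1\mid w,\mathbf t)&\le\Ent([J^j_tx_i]_1\mid w,t).\qedhere
\end{align*}
\end{proof}

For a box $P$, let $\Ent(P)$ be the entropy of the tile containing $x$, and put $h(P)=\Ent(P)+\log\operatorname{vol}P$.

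\begin{lemma}\label{boxes}
We have $h(u_tB\mid t)\ge\int_0^1h(I_s)\,ds-C(\mathcal D+1)$.
\end{lemma}

\begin{proof}
List the pairs $(i,j)$ with $1\le j<n_i$ in increasing order of $j/n_i$. Denote these ratios by $s_1\le\dots\le s_M$. Starting from the unit box $I^0$, form boxes $I^0\subset\dots\subset I^M$ by enlarging the sides in $E_i$ from $L^{j-1}$ to $L^j$ at the step $(i,j)$. Then
\begin{equation}\label{chain}
\int_0^1\Ent(I_s)\,ds=\Ent(I^M)+\sum_{\alpha=1}^M s_\alpha\,\Ent(I^{\alpha-1}\mid I^\alpha).
\end{equation}

Let $P^\alpha$ be the box each of whose sides is the larger of the corresponding sides of $B$ and $I^\alpha$. The tilings $u_tP^\alpha$ are nested, with $P^0=B$ and $P^M=I^M$. The tiling $u_tI^\alpha$ refines $u_tP^\alpha$. By the chain rule,
\[
\Ent(u_tB\mid t)\ge\Ent(u_tI^M\mid t)+\sum_\alpha\Ent(u_tP^{\alpha-1}\mid u_tI^\alpha,t).
\]
At the step $\alpha=(i,j)$, the box $P^{\alpha-1}$ is finer than $P^\alpha$ exactly in the coordinates $x_i^{(a)}(0)$ with $a<j$. So the corresponding term is $\Ent([J_t^jx_i]_{L^{j-1}}\mid u_tI^\alpha,t)$.

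The tilings $u_tI^\alpha$ and $I^\alpha$ have bounded overlap in both directions, so we may exchange them at a cost $O(1)$. By Lemma \ref{jet}, the term is at least $s_\alpha\Ent(I^{\alpha-1}\mid I^\alpha)-C(\mathcal D+1)$. Similarly $\Ent(u_tI^M\mid t)\ge\Ent(I^M)-\mathcal D-C$. The lemma follows from \eqref{chain} and the identity $\log\operatorname{vol}B=\int_0^1\log\operatorname{vol}I_s\,ds$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shear}]
By homogeneity we may assume that $\int\varrho=1$. Put $\mathcal Z=\int_0^1\|\varrho_{u_tB}\|_q^q\,dt$, and give $(x,t)$ the probability density
\[
\mathcal Z^{-1}\varrho(x)\,\varrho_{u_tB}(x)^{q-1}.
\]
Let $\mathcal D_1=\mathrm{KL}(\text{law of }x\,\|\,\varrho)$ and $\mathcal D_2=\mathrm{KL}(\text{law of }t\,\|\,dt)$. Then $\mathcal D_2\le\mathcal D$. With $\lambda=\mathbb E\log\varrho_{u_tB}(x)$, the chain rule gives
\[
\mathcal D_1+\mathcal D=(q-1)\lambda-\log\mathcal Z,\qquad
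h(u_tB\mid t)-\mathcal D_2=-q\lambda+\log\mathcal Z.
\]
We eliminate $\lambda$ and apply Lemma \ref{boxes}:
\begin{align*}
\log\mathcal Z&=-q(\mathcal D_1+\mathcal D)-(q-1)h(u_tB\mid t)+(q-1)\mathcal D_2\\
&\le-q\mathcal D_1-(q-1)\int_0^1h(I_s)\,ds-\bigl(q-(q-1)(C+1)\bigr)\mathcal D+(q-1)C.
\end{align*}
Choose $q>1$ so close to $1$ that the term in $\mathcal D$ is nonpositive.

Finally, let $P$ be any box, and let $\varphi$ be the density of $x$ averaged over the tiles of $P$. Jensen's inequality and the monotonicity of relative entropy give
\[
\log\|\varrho_P\|_q^q\ge\int\varphi\log\frac{\varrho_P^q}{\varphi}\ge-q\mathcal D_1-(q-1)h(P).
\]
Integrating this over $P=I_s$ completes the proof.
\end{proof}

\begin{thebibliography}{BGKKS}

\bibitem[BH]{BH} T.~B\'enard, W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).

\bibitem[BH2]{BH2} T.~B\'enard, W.~He, \emph{Effective Brascamp--Lieb inequalities}, arXiv:2511.11091.

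\bibitem[BCCT]{BCCT} J.~Bennett, A.~Carbery, M.~Christ, T.~Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. 17 (2008).

\bibitem[BGKKS]{BGKKS} J.~Bernstein, P.~Ganguly, B.~Kr\"otz, J.~Kuit, E.~Sayag, \emph{Sobolev gap of Harish-Chandra modules}, arXiv:2510.09370.

\bibitem[BR]{BR} J.~Bernstein, A.~Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[BD]{BD} J.~Bourgain, C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem[CC]{CC} E.~Carlen, D.~Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009).

\bibitem[CL]{CL} A.~Chabert, T.~Lefeuvre, \emph{Zonal states and improved $L^\infty$ bounds for eigenfunctions of magnetic Laplacians on hyperbolic surfaces}, arXiv:2603.12177.

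\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup, R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[Fo]{Fo} G.~Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem[GOZZ]{GOZZ} S.~Guo, C.~Oh, R.~Zhang, P.~Zorin-Kranich, \emph{Decoupling inequalities for quadratic forms}, Duke Math. J. 172 (2023).

\bibitem[He]{He} S.~Heinrich, \emph{Ultraproducts in Banach space theory}, J. Reine Angew. Math. 313 (1980).

\bibitem[Ko]{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[Li]{Li} Z.~Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.

\bibitem[Ne]{Ne} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. 70 (1959).

\bibitem[NV]{NV} P.~Nelson, A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

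\bibitem[Po]{Po} N.~S.~Poulsen, \emph{On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups}, J. Funct. Anal. 9 (1972).

\bibitem[PS]{PS} M.~Pramanik, A.~Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem[R1]{R1} A.~Reznikov, \emph{Rankin--Selberg without unfolding and bounds for spherical Fourier coefficients of Maass forms}, J. Amer. Math. Soc. 21 (2008).

\bibitem[R2]{R2} A.~Reznikov, \emph{Geodesic restrictions for the Casimir operator}, J. Funct. Anal. 261 (2011).

\bibitem[Ta]{Ta} D.~Tataru, \emph{On the regularity of boundary traces for the wave equation}, Ann. Scuola Norm. Sup. Pisa 26 (1998).

\end{thebibliography}

\end{document}
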